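# When Is Conditional Independence Testable? A Dichotomy for Regression Models in Hilbert Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider testing whether $X$ and $Y$ are conditionally independent given $Z$, where $X$ and $Y$ are bounded Hilbertian variables and the distribution of $Z$ is unrestricted. Any such test needs modelling assumptions, usually placed on the regressions of $X$ and $Y$ on $Z$. We determine which assumptions suffice. For an essentially arbitrary model for the pair of regression functions, exactly one of two things happens. Either some fixed alternative with non-zero conditional covariance makes the power of every test at most its size, at every sample size, or a single test is valid in finite samples and consistent against all such alternatives. The first case occurs precisely when the two regressions can jointly fit arbitrary signs on almost every sample from some distribution. Uniform detection is possible if and only if a joint fat-shattering dimension is finite at every scale. For finite-dimensional responses, we find the best separation rate that this dimension can guarantee, up to a factor $\log^2 n$. Our test is a generalised Hilbertian covariance measure whose residuals come from defensive forecasts. It needs no product condition on prediction errors, and it can succeed when neither regression function can be estimated.

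## 1 Introduction

Tests of the conditional independence $X\perp\!\!\!\perp Y\mid Z$ decide which variables enter a regression and which edges enter a graphical or causal model. Shah and Peters (2020) proved that when $Z$ is continuous, no such test has power above its size at any alternative. Lundborg, Shah and Peters (2022), henceforth LSP, proved that for functional $Z$ this remains true among Gaussian distributions.

A useful test can therefore control its size on only part of the null, which LSP call its effective null hypothesis. They propose describing that part through the regression functions
$$f(z)=\mathbb E(X\mid Z=z),\qquad g(z)=\mathbb E(Y\mid Z=z).$$
Their Generalised Hilbertian Covariance Measure (GHCM) is valid, under regularity conditions, when $f$ and $g$ can be estimated with mean squared errors whose product is $o(1/n)$. This condition is only sufficient, so the basic question remains: *which assumptions on $f$ and $g$ make conditional independence testable?*

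The product condition can be improved under smoothness or sparsity (Robins et al., 2008; Neykov et al., 2021; Bradic et al., 2022). Doubly robust inference tolerates one inconsistent regression under further conditions on the fits (Dukes et al., 2024; van der Laan et al., 2024). For general function classes, the closest results are those of Gu et al. (2026) and Gu (2026); see also Hu and Simchi-Levi (2026). In the partially linear model, they replace the product of two estimation errors by the square of one, using moment constraints on the debiasing weights. These results need at least one class to be learnable, and their lower bounds concern particular classes.

In the other direction, Kraft (1955) and Le Cam and Schwartz (1960) give abstract criteria for the existence of tests. Boeken et al. (2026) apply topological criteria to conditional independence, and Sutherland (2026) studies pointwise size control. To our knowledge, no necessary and sufficient condition on the regression model has been given.

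Our conditions come from learning theory. Hu and Peale (2023) introduced the mutual fat-shattering dimension of two function classes to characterise multicalibration, and the dimension we use extends theirs to joint models. Our almost sure version of it is modelled on Talagrand's (1987) description of Glivenko–Cantelli classes.

### 1.1 Our main contributions and organisation of the paper

**Joint interpolation is the only obstruction to testing.** Section 2 gives necessary and sufficient conditions for detecting every fixed alternative (Theorem 1) and for detecting alternatives uniformly (Theorem 2). We assume no smoothness, convexity or product structure.

**Whenever the problem is solvable, a GHCM solves it.** In Section 3 we keep the GHCM statistic and change the regressions. The two predictions are chosen together, by defensive forecasting (Vovk et al., 2005), so that their errors are nearly orthogonal even when neither error is small. The test has finite-sample size and power guarantees (Theorem 3).

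**The resulting rate is the best that the dimension allows.** Theorem 4 gives upper and lower bounds that match up to $\log^2 n$. If the dimension grows like $\gamma^{-\kappa}$ at scale $\gamma$, separation of order $n^{-1/2}$ is detectable for $\kappa<2$, and this can fail for $\kappa>2$.

Section 5 discusses limitations. All proofs are in the supplementary material.

### 1.2 Preliminaries and notation

Let $\mathcal H_X,\mathcal H_Y$ be separable Hilbert spaces and $\mathcal Z$ a standard Borel space, for example a separable space of curves. All distributions considered satisfy $\|X\|,\|Y\|\le1$. We observe i.i.d. copies $(x_i,y_i,z_i)$, $i\in[n]$, and call $z^{(n)}=(z_1,\dots,z_n)$ the design. Put
$$\mathscr C_P(Z)=\mathrm{Cov}_P(X,Y\mid Z),\qquad \mathscr K_P=\mathbb E_P\,\mathscr C_P(Z).$$
These operators carry the Hilbert–Schmidt norm, for which $\|u\otimes v\|=\|u\|\|v\|$.

A *model* $\mathcal M$ is a non-empty set of pairs $(f,g)$ of Borel functions on $\mathcal Z$. We write $\mathcal P(\mathcal M)$ for the distributions whose regression functions have versions in $\mathcal M$, and $\mathcal P_0(\mathcal M)$ for those that also satisfy $X\perp\!\!\!\perp Y\mid Z$. The size of a test is its largest rejection probability over $\mathcal P_0(\mathcal M)$. Alternatives need not belong to $\mathcal P(\mathcal M)$.

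Except in Section 4.1, we make two assumptions.

- **(A1)** The functions $f$ and $g$ take values in compact sets $\mathcal A$ and $\mathcal B$, contained in the centred balls of radius $1/2$.
- **(A2)** Some countable $\mathcal M_0\subseteq\mathcal M$ approximates each member of $\mathcal M$ arbitrarily well on each finite subset of $\mathcal Z$.

The radius in (A1) leaves room for noise. Compactness is automatic in finite dimensions, and otherwise plays the part of the tightness condition of LSP. Assumption (A2) serves only to ensure measurability.

## 2 The boundary between hard and testable models

**Definition 1.** Distinct points $z_1,\dots,z_k$ are *$\gamma$-shattered* by $\mathcal M$ if there are unit vectors $h_i\in\mathcal H_X$, $h_i'\in\mathcal H_Y$ and numbers $t_i,t_i'$ with the following property. For every $\sigma\in\{-1,1\}^k$, some $(f,g)\in\mathcal M$ satisfies
$$\sigma_i\{\langle f(z_i),h_i\rangle-t_i\}>\gamma\quad\text{and}\quad\sigma_i\{\langle g(z_i),h_i'\rangle-t_i'\}>\gamma\qquad\text{for all }i.$$
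The *joint dimension* $D_\gamma$ is the supremum of the sizes of $\gamma$-shattered sets, and $D_\gamma(z^{(n)})$ is the largest size of such a set within the design.

The model is *interpolating* if there are $\gamma>0$ and a distribution $\mu$ on $\mathcal Z$ such that, for every $k$, an i.i.d. sample of size $k$ from $\mu$ is almost surely distinct and $\gamma$-shattered.

For real responses and $\mathcal M=\mathcal F\times\mathcal G$, the joint dimension is the largest size of a set fat-shattered by both classes, as in Hu and Peale (2023). It can be finite when both classes have infinite dimension.

**Theorem 1.**

(a) *If $\mathcal M$ is interpolating, there is a distribution $Q$ with $\mathscr K_Q\ne0$ such that, for every $n$ and every test $\psi_n$,*
$$\mathbb P_Q(\psi_n=1)\le\sup_{P\in\mathcal P_0(\mathcal M)}\mathbb P_P(\psi_n=1).$$

(b) *If $\mathcal M$ is not interpolating, then for each $\alpha\in(0,1)$ there are tests $\psi_n$, of size at most $\alpha$ for every $n$, such that $\mathbb P_Q(\psi_n=1)\to1$ for every $Q$ under which $\mathscr C_Q(Z)$ is not almost surely zero.*

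To describe uniform detection, fix $0<\alpha<\beta<1$ and let
$$\rho_n(\mathcal M)=\sup\{\|\mathscr K_Q\|:\text{ no test of size at most }\alpha\text{ has power at least }\beta\text{ at }Q\}.$$
This is the largest expected conditional covariance that the null can conceal from $n$ observations.

**Theorem 2.**

(a) *If $D_\gamma<\infty$ for every $\gamma>0$, then $\rho_n(\mathcal M)\to0$.*

(b) *If $D_\gamma=\infty$ for some $\gamma>0$, then $\rho_n(\mathcal M)\ge\gamma^2/2$ for every $n$. For real responses, this bound holds as soon as $D_\gamma\ge Cn^2\log^2(n/\gamma)$, where $\gamma\le 1/2$ and $C$ depends only on $\alpha,\beta$.*

Theorem 1 and the equivalence in Theorem 2 also hold when $X$ and $Y$ are required to be categorical, coded as standard basis vectors multiplied by $1/2$. The regression functions are then the conditional distributions, and $\mathscr C_Q(Z)=0$ is equivalent to conditional independence. In that setting the theorems classify, subject to (A2), all null hypotheses that leave the distribution of $Z$ free.

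**Example 1 (functional regression).** Let $\mathcal Z$ be an infinite-dimensional separable Hilbert space. Let $\mathcal F_B$ consist of the functions $\frac12\tanh\langle\theta,\cdot\rangle$ with $\|\theta\|\le B$.

Samples from a Gaussian distribution with injective covariance are linearly independent, so $\mathcal F_\infty\times\mathcal F_\infty$ is interpolating. This parallels the hardness theorem of LSP.

Now let $B<\infty$ and leave $g$ unrestricted. By the Lipschitz property, two $\gamma$-shattered points are at least $4\gamma/B$ apart, and a large sample from any distribution is likely to contain two closer points. So this model is not interpolating, and Theorem 1(b) applies. There is no uniform rate, because long orthogonal vectors are shattered.

**Example 2 (neither regression is estimable).** Let $\mathcal Z=\mathbb R^2$, and consider functions with values in $[-1/2,1/2]$. Let $\mathcal F$ contain those that are non-decreasing in both coordinates. Let $\mathcal G$ contain those that are non-decreasing in the first and non-increasing in the second.

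Each class fits arbitrary values along a line, so neither regression can be estimated uniformly over distributions of $Z$. Moreover, $\mathcal F\times\mathcal F$ is interpolating.

However, any two points are comparable in one of the two partial orders. A class cannot shatter two points that are comparable in its order if their thresholds are within $2\gamma$. Sorting points by their two thresholds gives $D_\gamma\le\lceil1/(2\gamma)\rceil^2$ for $\mathcal F\times\mathcal G$. Theorem 4 below then gives $\rho_n=O(n^{-1/2}\log^2n)$.

## 3 Methodology

### 3.1 Motivation

Write $f_i=f(z_i)$ and $g_i=g(z_i)$. Let $p_i,q_i$ be predictions of $x_i,y_i$ formed from the whole design and the first $i-1$ responses. The average
$$\bar{\mathscr R}=\frac1n\sum_{i=1}^n(x_i-p_i)\otimes(y_i-q_i)$$
differs from $\mathscr K_P$ by a martingale term of order $n^{-1/2}$ and by the bias
$$\frac1n\sum_{i=1}^n(f_i-p_i)\otimes(g_i-q_i).\tag{1}$$
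The product condition comes from applying the Cauchy–Schwarz inequality to (1).

Suppose instead that, for each $i$, we knew one of $f_i$ and $g_i$. If $f_i$ is known, then $(f_i-p_i)\otimes(y_i-q_i)$ is an observable, unbiased substitute for the $i$th term of (1), and similarly if $g_i$ is known. We could then choose the predictions to keep the sum of these substitutes small. It turns out that we can do this simultaneously for every member of a list of guesses, at a cost that is logarithmic in the length of the list.

**Definition 2.** A *split* $s=(S,a,b)$ consists of a set $S\subseteq[n]$ and vectors $(a_i)_{i\in S}$ and $(b_i)_{i\notin S}$ in the unit balls of $\mathcal H_X$ and $\mathcal H_Y$. A finite family of splits is a *$\gamma$-cover* if, for each $(f,g)\in\mathcal M$, it contains a split with
$$\|f_i-a_i\|\le\gamma\ \ (i\in S),\qquad\|g_i-b_i\|\le\gamma\ \ (i\notin S).$$

### 3.2 The defensive GHCM

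Fix $\eta\in(0,1/2)$ and levels $0\le J\le J'$, and put $\gamma_j=2^{-j}$. For $J\le j\le J'$, let $\mathcal S_j$ be a $\gamma_j$-cover with $\log|\mathcal S_j|\le H_j$, where $H_j$ is non-decreasing. The levels, covers and $H_j$ may depend measurably on the design. Put
$$\ell_j=2H_j+j+4+\log(1/\eta),\qquad\lambda_j=\frac{\min\{1,(\ell_j/n)^{1/2}\}}{18\gamma_j}.$$

Let $\mathcal W$ be the product of the two closed unit balls, and write $w_i=(x_i,y_i)$. A *check* $\nu$ assigns to each $i$ and each candidate prediction $m=(p,q)\in\mathcal W$ a linear map $A_{\nu,i}(m)$, acting on pairs $(u,v)\in\mathcal H_X\oplus\mathcal H_Y$. For a split $(S,a,b)$, let $d_i=a_i-p$ if $i\in S$, and $d_i=b_i-q$ otherwise. At level $j$ we use three kinds of check.

- **Kind I**, one for each split in $\mathcal S_j$. The map is $\langle d_i,u\rangle/96$ for $i\in S$, and $\langle d_i,v\rangle/96$ otherwise.
- **Kind II**, one for each split in $\mathcal S_j$. The map is $d_i\otimes v/96$ for $i\in S$, and $u\otimes d_i/96$ otherwise.
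- **Kind III**, for $j>J$, one for each pair $(S,a,b)\in\mathcal S_{j-1}$, $(S',a',b')\in\mathcal S_j$. The map is $\lambda_j(a_i'-a_i)\otimes v$ if $i\in S\cap S'$ and $\|a_i'-a_i\|\le3\gamma_j$. It is $\lambda_j\,u\otimes(b_i'-b_i)$ if $i\notin S\cup S'$ and $\|b_i'-b_i\|\le3\gamma_j$. Otherwise it is zero.

Kind I makes one of the two predictions accurate at each point. Kind II controls the substitutes for the bias, and Kind III links successive scales. All of these maps have operator norm at most $1/6$. The checks of each kind at level $j$ share the weight $2^{-j-3}$ equally, so the weights $\pi_\nu$ sum to at most $3/4$.

Let $\varphi(B)=(1+\|B\|^2)^{1/2}$, and define
$$B_{\nu,i}=\sum_{l\le i}A_{\nu,l}(m_l)(w_l-m_l),\qquad\Gamma_{\nu,i}=\sum_{l\le i}\|A_{\nu,l}(m_l)\|_{\rm op}^2,$$
$$\Psi_i(m)=\sum_\nu\pi_\nu\,e^{\varphi(B_{\nu,i-1})-12\Gamma_{\nu,i-1}}\,\frac{A_{\nu,i}(m)^*B_{\nu,i-1}}{\varphi(B_{\nu,i-1})}.$$
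For $i=1,\dots,n$ in turn, choose $m_i=(p_i,q_i)\in\mathcal W$ so that
$$\langle\Psi_i(m_i),w-m_i\rangle\le0\qquad\text{for all }w\in\mathcal W.\tag{2}$$
Lemma 4 in the supplement shows that this is possible.

The *defensive GHCM* rejects when $\|\bar{\mathscr R}\|>\Delta_n$, where
$$\Delta_n=12\sqrt{\frac{\log(2/\eta)}n}+3\gamma_J^2+\frac{288\,\ell_J}n+108\sum_{j=J+1}^{J'}\gamma_j\sqrt{\frac{\ell_j}n}+2\gamma_{J'}.\tag{3}$$
The quantity $n\|\bar{\mathscr R}\|^2$ is the GHCM statistic of LSP, computed from the new residuals without centring.

## 4 Theoretical properties

### 4.1 Size and power

The following result needs only the existence of the covers, and not (A1) or (A2).

**Theorem 3.** *For every $n$ and every $P\in\mathcal P(\mathcal M)$,*
$$\mathbb P_P\big(\|\bar{\mathscr R}-\mathscr K_P\|\le\Delta_n\big)\ge1-2\eta.$$
*Hence the defensive GHCM has size at most $2\eta$. It has power at least $1-2\eta$ at every $P\in\mathcal P(\mathcal M)$ with $\|\mathscr K_P\|>2\sup_{z^{(n)}}\Delta_n$.*

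Suppose, for example, that $\mathcal F$ and $\mathcal G$ have uniform-norm entropy $O(\gamma^{-\kappa})$ with $0<\kappa<2$. Assume only that $f$ agrees with a member of $\mathcal F$ on an unknown set from a VC class, and that $g$ agrees with a member of $\mathcal G$ off that set. Sauer's lemma gives $H_j=O(\gamma_j^{-\kappa}+\log n)$. Taking $\gamma_J\asymp n^{-1/(2+\kappa)}$ and $\gamma_{J'}\asymp1/n$ gives $\Delta_n=O(n^{-1/2})$.

The responses here may be functional, and both regression models may be wrong on large regions. When the unknown set is all of $\mathcal Z$, we recover a one-sided guarantee of the type obtained by Gu et al. (2026) and Gu (2026).

### 4.2 From shattering to covers

Let $N\ge1$ be such that $\mathcal A$ and $\mathcal B$ each have a $\gamma/2$-net of at most $N$ of their own points. Put
$$\Lambda(t)=\log\sum_{l\le t}\binom nlN^{4l}.$$

**Proposition 1.** *For every design there is an $8\gamma$-cover $\mathcal S$, depending measurably on the design, with*
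$$\log|\mathcal S|\le\Lambda\big(2\Lambda(D_\gamma(z^{(n)}))\big)\le2D_\gamma(z^{(n)})\log^2(1+nN^4).$$
*For fixed $\gamma$, we have $\log|\mathcal S|=o(n)$ whenever $D_\gamma(z^{(n)})=o(n)$.*

### 4.3 Separation rates

For a non-increasing function $d:(0,1/2]\to\{0,1,\dots,\infty\}$, define
$$r_n(d)=\sup_{0<\gamma\le1/2}\ \min\Big\{\gamma,\ \gamma\sqrt{d_\gamma/n},\ d_\gamma/n\Big\}.$$

**Theorem 4.** *Let $\mathcal H_X,\mathcal H_Y$ be finite-dimensional and $n\ge2$. There are $c,C>0$, depending only on their dimensions and on $\alpha,\beta$, such that the following hold.*

(a) *Every model satisfies*
$$\rho_n(\mathcal M)\le C\{n^{-1/2}+r_n(D)\log^2n\}.$$
*A single test of size at most $\alpha$ has power at least $\beta$ at every member of $\mathcal P(\mathcal M)$ whose $\|\mathscr K_P\|$ exceeds this bound.*

(b) *For every $d$, there is a product model with real responses such that $D_\gamma\le d_\gamma$ for all $\gamma$ and*
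$$\rho_n(\mathcal M)\ge c\{n^{-1/2}+r_n(d)\}.$$
*The alternative that attains this bound lies in $\mathcal P(\mathcal M)$.*

If $D_\gamma\le D_0$ at all scales, then $r_n\le D_0/n$. If $D_\gamma\asymp\gamma^{-\kappa}$, then $r_n\asymp n^{-2/(2+\kappa)}$ for $\kappa\le2$, and $r_n\asymp n^{-1/\kappa}$ for $\kappa\ge2$.

To compare with the product condition, suppose two classes have exponents $\kappa_F,\kappa_G$ and are estimated at the usual squared-error rates $n^{-2/(2+\kappa_F)}$ and $n^{-2/(2+\kappa_G)}$. The product condition then requires $\kappa_F\kappa_G<4$. Theorem 4 requires only that the joint exponent be below $2$. That exponent is at most $\min(\kappa_F,\kappa_G)$, and Example 2 shows that it can be finite when both are infinite.

## 5 Conclusion

A regression model supports conditional independence testing exactly when it prevents the two regression functions from oscillating freely at the same points. Estimability of either function is sufficient but not necessary.

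The results have several limitations. Responses are bounded. The negative results use the freedom in the distribution of $Z$, and restricting that distribution leads to a different problem. For non-categorical responses, we detect only dependence that appears in the conditional covariance.

Theorem 4 is sharp over models of a given dimension, and does not give the exact rate for each individual model. Finally, the threshold (3) is conservative and the covers can be very large. It would be valuable to find a practical version that uses only a regression oracle.

---

# Supplementary material

Section A contains the combinatorial arguments, Section B the negative results, and Section C the analysis of the test.

## A Counting cubes

Consider a finite alphabet in which certain pairs of distinct letters are declared *far*, and a set $\mathcal C$ of words of a fixed length. A *cube* is a set $T$ of coordinates together with a far pair for each $i\in T$. The set $\mathcal C$ *realises* the cube if every choice of one letter from each pair occurs, on $T$, in some word of $\mathcal C$.

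Let $s(\mathcal C)$ be the number of realised cubes. This includes the empty cube when $\mathcal C\neq\emptyset$. Let $\mathcal C_{i,\omega}$ be the set of words with letter $\omega$ at coordinate $i$.

**Lemma 1.** *If $\omega,\omega'$ are far, then $s(\mathcal C_{i,\omega})+s(\mathcal C_{i,\omega'})\le s(\mathcal C)$.*

*Proof.* A cube realised by either subset does not involve $i$, and is realised by $\mathcal C$. If both subsets realise it, adjoining $(i,\{\omega,\omega'\})$ gives a further cube realised by $\mathcal C$. ∎

### A.1 Proof of Proposition 1

We adapt the halving argument of Alon et al. (2021). For $(f,g)\in\mathcal M_0$, round $f_i$ and $g_i$ to nearest points of the nets. This gives a set $\mathcal C$ of words of length $n$, whose letters are pairs $(a,b)$. The set $\mathcal C$ is a measurable function of the design, and the construction below depends only on $\mathcal C$.

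Call $(a,b)$ and $(a',b')$ far if $\|a-a'\|>3\gamma$ and $\|b-b'\|>3\gamma$. The design points of a realised cube are distinct, since equal points carry equal letters. They are also $\gamma$-shattered: use the hyperplanes that bisect the far pairs. Hence $s(\mathcal C)\le e^{\Lambda(D)}$, where $D=D_\gamma(z^{(n)})$.

Fix a word $\omega\in\mathcal C$, and start with $\mathcal C'=\mathcal C$. While some $i$ satisfies $s(\mathcal C'_{i,\omega_i})\le s(\mathcal C')/2$, replace $\mathcal C'$ by $\mathcal C'_{i,\omega_i}$. Since $\omega$ remains in $\mathcal C'$, this stops after at most $2\Lambda(D)$ steps. The final set is determined by the coordinates and letters used, so there are at most $\exp\Lambda(2\Lambda(D))$ final sets.

We associate one split with each final set $\mathcal C'$. Let $U_i$ be the set of letters $\omega'$ with $s(\mathcal C'_{i,\omega'})>s(\mathcal C')/2$. Every word whose procedure ends at $\mathcal C'$ has its $i$th letter in $U_i$. By Lemma 1, $U_i$ contains no far pair.

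Pick $(a,b)\in U_i$. If all first components in $U_i$ are within $6\gamma$ of $a$, put $i\in S$ and $a_i=a$.

Otherwise some $(a',b')\in U_i$ has $\|a'-a\|>6\gamma$, and so $\|b'-b\|\le3\gamma$. Every letter of $U_i$ has first component more than $3\gamma$ from $a$ or from $a'$. Its second component is therefore within $3\gamma$ of $b$ or $b'$, and so within $6\gamma$ of $b$. In this case put $i\notin S$ and $b_i=b$.

These splits approximate $\mathcal M_0$ to within $6.5\gamma$, and hence $\mathcal M$ to within $8\gamma$ by (A2). The remaining claims follow from $\Lambda(t)\le t\log(1+nN^4)$ and, for $0<t\le n$, from $\Lambda(t)\le t\log(enN^4/t)$. ∎

## B Hardness results

We approximate alternatives by mixtures of nulls with large finite support, as in Kim et al. (2022). If a mixture of the laws $P^{\otimes n}$, $P\in\mathcal P_0(\mathcal M)$, is within total variation distance $\epsilon$ of $Q^{\otimes n}$, then the power of any test at $Q$ is at most its size plus $\epsilon$.

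**Lemma 2.** *Let $z_1,\dots,z_k$ be distinct, let $(a_l,b_l)\in\mathcal A\times\mathcal B$, and let $0<\delta\le1/2$. Suppose that some $(f,g)\in\mathcal M$ has $\|f(z_l)-a_l\|\le\delta$ and $\|g(z_l)-b_l\|\le\delta$ for all $l$. Then some $P\in\mathcal P_0(\mathcal M)$ is within total variation distance $4\delta$ of the uniform distribution on the triples $(a_l,b_l,z_l)$.*

*Proof.* Draw $l$ uniformly, and draw independent Bernoulli$(2\delta)$ variables $I,I'$. Put $Z=z_l$ and
$$X=a_l+I\,\frac{f(z_l)-a_l}{2\delta},\qquad Y=b_l+I'\,\frac{g(z_l)-b_l}{2\delta}.$$
These variables have norm at most $1$, are conditionally independent given $Z$, and have conditional means $f(Z)$ and $g(Z)$. ∎

For categorical responses, replace each value $(a,b)$ in Sections B.1 and B.2 by independent categorical variables with means $a$ and $b$. This does not change $\mathscr K_Q$. Lemma 2 then holds with a constant multiple of $\delta$, taking $P$ to have conditional means $f$ and $g$.

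### B.1 Proof of Theorem 1(a)

An interpolating model satisfies the hypothesis of the following lemma, which therefore proves Theorem 1(a).

**Lemma 3.** *Suppose that, for some $\gamma$ and $\mu$, the ratio $D_\gamma(z^{(n)})/n$ does not tend to zero in probability under i.i.d. sampling from $\mu$. Then $\mathcal M$ is interpolating, and the conclusion of Theorem 1(a) holds.*

*Proof.* The inequalities in Definition 1 are strict, so (A2) makes all the shattering events below Borel.

*Step 1: fixing the hyperplanes.* The functions $a\mapsto\langle a,h\rangle-t$, with $\|h\|=1$ and $|t|\le1$, form a totally bounded subset of $C(\mathcal A)$. The same holds on $\mathcal B$. Take finite $\gamma/2$-nets of these two families. For a pair $(\phi,\phi')$ of net elements, put
$$U_\pm=\{(a,b):\pm\phi(a)>\gamma/2,\ \pm\phi'(b)>\gamma/2\}.$$
Let $C_k$ be the set of $z\in\mathcal Z^k$ such that, for every $\sigma$, some $(f,g)\in\mathcal M_0$ has $(f(z_i),g(z_i))\in U_{\sigma_i}$ for all $i$.

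By the pigeonhole principle, there are a pair $(\phi,\phi')$ and $c>0$ with the following property for infinitely many $n$. With probability at least $c$, some $k=\lceil cn\rceil$ design points form a tuple in $C_k$. A union bound gives $2^n\mu^{\otimes k}(C_k)\ge c$. Hence, for some constant $L$ and infinitely many $k$,
$$\mu^{\otimes k}(C_k)\ge e^{-Lk}.$$

*Step 2: an exchangeable limit.* For each such $k$, draw $z$ from $\mu^{\otimes k}$ conditioned on $C_k$, and independently draw uniform signs $\sigma$. Take the first $(f,g)\in\mathcal M_0$ that realises $\sigma$, and randomly permute the tuples
$$(z_i,\sigma_i,a_i,b_i)=(z_i,\sigma_i,f(z_i),g(z_i)).$$
Give $\mathcal Z$ a compact metric topology that generates its $\sigma$-algebra. Along a subsequence, the laws of the first $j$ tuples converge weakly for every $j$, and the limits define an infinite exchangeable sequence. In the limit, the signs are uniform and independent of the $z_i$, and $(a_i,b_i)\in\bar U_{\sigma_i}$.

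Define
$$e_j(z,a,b)=\inf_{(f,g)\in\mathcal M_0}\ \max_{i\le j}\ \{\|f(z_i)-a_i\|+\|g(z_i)-b_i\|\}.$$
Before passing to the limit, $e_j=0$ almost surely. We claim that this also holds in the limit.

The law of $(z_1,\dots,z_k)$ has relative entropy at most $Lk$ with respect to $\mu^{\otimes k}$. By superadditivity and exchangeability, the law of $(z_1,\dots,z_j)$ has relative entropy at most $2Lj$. It therefore gives mass at most $(2Lj+\log2)/\log(1/\epsilon)$ to any set of $\mu^{\otimes j}$-measure at most $\epsilon$.

The map $z\mapsto e_j(z,\cdot,\cdot)$ into $C((\mathcal A\times\mathcal B)^j)$ is measurable. By Lusin's theorem, it is continuous on a compact set $F$ with $\mu^{\otimes j}(F)\ge1-\epsilon$. The event $\{z\in F,\ e_j=0\}$ is thus closed. The portmanteau theorem, followed by letting $\epsilon\to0$, proves the claim.

By de Finetti's theorem and the law of large numbers, there is a law $R$ of a single tuple $(z,\sigma,a,b)$ with three properties:

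- $\sigma$ is uniform and independent of $z$;
- $(a,b)\in\bar U_\sigma$ almost surely;
- $e_j=0$ almost surely under $R^{\otimes j}$, for every $j$.

Let $\mu'$ be the law of $z$ under $R$. Given almost any sample from $\mu'$, every sign pattern has positive conditional probability. Almost every sample is therefore distinct and $\gamma/4$-shattered, so $\mathcal M$ is interpolating.

*Step 3: the alternative.* Partition $\bar U_+$ and $\bar U_-$ into finitely many Borel cells of diameter at most $\epsilon$. There are cells $V_\pm\subseteq\bar U_\pm$ that both have positive conditional probability given $z$, for all $z$ in a set $E$ with $\mu'(E)>0$.

Under $Q$, let $Z\sim\mu'(\cdot\mid E)$. Given $Z$, draw $(X,Y)$ from the equal mixture of the conditional laws of $(a,b)$ given $V_+$ and given $V_-$. For any points $(a^\pm,b^\pm)\in V_\pm$,
$$\mathscr K_Q=\tfrac14(a^+-a^-)\otimes(b^+-b^-)+O(\epsilon).$$
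Both differences have norm at least $\gamma$, so $\mathscr K_Q\neq0$ for small $\epsilon$.

The law $Q$ is absolutely continuous with respect to the law of $(a,b,z)$ under $R$. Hence a sample of any size $k$ from $Q$ almost surely has distinct $z$-values and $e_k=0$. Apply Lemma 2 to this sample to obtain a random null $P$.

Drawing $n$ times with replacement from $k$ i.i.d. triples gives an i.i.d. sample unless an index is repeated. So the mixture of the laws $P^{\otimes n}$ is within $n^2/(2k)+4n\delta$ of $Q^{\otimes n}$. Let $k\to\infty$ and $\delta\to0$. ∎

### B.2 Proof of Theorem 2(b)

Put $\epsilon=(\beta-\alpha)/2$, $k=\lceil n^2/\epsilon\rceil$ and $\delta=\min\{\gamma/4,\epsilon/(8n)\}$. Take $\delta$-nets of $\mathcal A$ and $\mathcal B$, each with at most $N$ of their own points.

Let $z_1,\dots,z_d$ be $\gamma$-shattered, with witnesses $(f_\sigma,g_\sigma)$. Encode each $\sigma$ by the word whose $i$th letter consists of $\sigma_i$ and the rounded values of $f_\sigma(z_i)$ and $g_\sigma(z_i)$. Call two letters far if their signs differ. There are at most $M=dN^4$ choices of a coordinate and a far pair.

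Following Alon et al. (1997), we show by induction that any $(2M)^j$ of these words realise at least $2^j$ cubes. The case $j=0$ is clear. For $j\ge1$, arrange the words in pairs. Each pair has far letters at some coordinate, so at least $(2M)^{j-1}$ pairs share the same coordinate and far pair. Lemma 1 and the induction hypothesis complete the step.

There are at most $(M+1)^{k'}$ cubes of size below $k'$. The $2^d$ words therefore realise a cube of size $k'$ provided that
$$\lfloor d/\log_2(2M)\rfloor>k'\log_2(M+1).\tag{4}$$
Let $(a_i^\pm,b_i^\pm)$ be the rounded values in this cube, and put $u_i=(a_i^+-a_i^-)/2$ and $v_i=(b_i^+-b_i^-)/2$. Both have norm at least $\gamma-\delta\ge3\gamma/4$.

If $D_\gamma=\infty$, take $k'=kN^4$ and $d$ large enough for (4). Retain $k$ coordinates that have the same far pair.

For real responses, take $k'=2k$ and retain $k$ coordinates on which $u_iv_i$ has the same sign. In this case $N=O(n/\gamma)$, so (4) holds with $d$ a large multiple of $n^2\log^2(n/\gamma)$.

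Let $Q$ be uniform on the $2k$ triples $(a_i^\pm,b_i^\pm,z_i)$ that remain. In either case,
$$\|\mathscr K_Q\|=\Big\|\frac1k\sum_iu_i\otimes v_i\Big\|\ge\gamma^2/2.$$
For each sign pattern $\sigma$ on these $k$ points, apply Lemma 2 to the triples $(a_i^{\sigma_i},b_i^{\sigma_i},z_i)$. The uniform mixture of the resulting product laws is within $n^2/(2k)+4n\delta\le\epsilon$ of $Q^{\otimes n}$. No test of size at most $\alpha$ therefore has power $\beta$ at $Q$. ∎

### B.3 Proof of Theorem 4(b)

Put $c_0=(\beta-\alpha)/3$, and take responses in $\{-1,1\}$. The models below contain $(0,0)$. Compare independent uniform signs with uniform signs of correlation $c_0/\sqrt n$. The $\chi^2$-divergence of the product laws is at most $e^{c_0^2}-1$, which gives $\rho_n\ge c_0/\sqrt n$. If $r_n(d)=0$, take $\mathcal M=\{(0,0)\}$.

Otherwise choose $\gamma$ at which the minimum defining $r_n(d)$ is at least $r_n(d)/2$. Put
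$$k=\min(d_\gamma,n),\qquad v=c_0\sqrt{k/n},\qquad u=\min(\gamma,v).$$
Then $uv\ge c_0^2\,r_n(d)/2$.

Let $\mathcal Z=\{-1,1\}^k$, and let $\xi_T(z)=\prod_{i\in T}z_i$ for non-empty $T\subseteq[k]$. Take
$$\mathcal F=\{0\}\cup\{u\xi_T\}_T,\qquad\mathcal G=\{0\}\cup\{v\xi_T\}_T.$$
Since $|\mathcal F|=2^k$, the model $\mathcal F\times\mathcal G$ has joint dimension at most $k$ at scales below $u$. It has dimension zero at all other scales, so its dimension is bounded by $d$.

With respect to the uniform distribution, let $Q$ have density $1+uvxy$, and let $P_T$ have density $(1+u\xi_Tx)(1+v\xi_Ty)$. Then $P_T$ is a null, $Q\in\mathcal P(\mathcal M)$, and $\mathscr K_Q=uv$. Orthogonality of the $\xi_T$ gives
$$\mathbb E_Q\Big(\frac{dP_T}{dQ}\frac{dP_{T'}}{dQ}\Big)=1+\tau\,\mathbb 1_{\{T=T'\}},\qquad\tau\le\frac{u^2+v^2}{1-uv}\le\frac{4c_0^2k}{n}.$$
The uniform mixture of the $P_T^{\otimes n}$ therefore has $\chi^2$-divergence from $Q^{\otimes n}$ at most
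$$\frac{e^{4c_0^2k}-1}{2^k-1}\le\frac{4c_0^2}{\log2}.$$
The inequality uses convexity and $4c_0^2\le\log2$. The total variation distance is below $\beta-\alpha$, so $\rho_n\ge uv$. ∎

## C Analysis of the test

### C.1 Calibration

**Lemma 4.** *Solutions of (2) exist and can be chosen measurably. Let $P$ be any distribution with $\|X\|,\|Y\|\le1$, and put $\bar w_i=(f_i,g_i)$. For any $\eta'\in(0,1)$, with probability at least $1-\eta'$, every check satisfies*
$$\Big\|\sum_{i=1}^nA_{\nu,i}(m_i)(\bar w_i-m_i)\Big\|\le24\Gamma_{\nu,n}+2\log(e/\pi_\nu)+\log(1/\eta').\tag{5}$$
*This remains true if finitely many checks of Kind I are added, provided that the total weight is at most $1$.*

*Proof.* Let $E_X$ be the span of $x_1,\dots,x_{i-1}$ and of all the vectors $a_l$ in the splits. Define $E_Y$ similarly, and put $E=E_X\oplus E_Y$, which is finite-dimensional.

By induction, the earlier predictions lie in $E$. Hence $\Psi_i$ maps $\mathcal W\cap E$ continuously into $E$. By Brouwer's theorem, the map sending $m$ to the projection of $m+\Psi_i(m)$ onto $\mathcal W\cap E$ has a fixed point.

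This point satisfies (2) for $w\in\mathcal W\cap E$. It then satisfies (2) for all $w\in\mathcal W$, because orthogonal projection onto $E$ maps $\mathcal W$ into itself. The solutions in $E$ form a non-empty compact set depending measurably on the data, so a measurable selection exists.

Next, let $\|A\|_{\rm op}\le1/6$ and $G=A(w-w')$, with $w,w'\in\mathcal W$. Then $\|G\|^2\le8\|A\|_{\rm op}^2\le1/4$. Put $t=\langle B,G\rangle/\varphi(B)$, so that $|t|\le\|G\|$. Concavity of the square root gives $\varphi(B+G)\le\varphi(B)+t+\|G\|^2/2$. Since $t-t^2\le\log(1+t)$ for $|t|\le1/2$,
$$\exp\{\varphi(B+G)-\varphi(B)-12\|A\|_{\rm op}^2\}\le1+t.\tag{6}$$

Let $\Phi_i=\sum_\nu\pi_\nu\exp\{\varphi(B_{\nu,i})-12\Gamma_{\nu,i}\}$. By (6) and (2),
$$\Phi_i\le\Phi_{i-1}+\langle\Psi_i(m_i),w_i-m_i\rangle\le\Phi_{i-1}.$$
Thus $\Phi_n\le e$, and so $\|B_{\nu,n}\|\le12\Gamma_{\nu,n}+\log(e/\pi_\nu)$ for every $\nu$.

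Now replace $w_l-m_l$ by $w_l-\bar w_l$ in the definition of $B_{\nu,i}$, and call the result $\tilde B_{\nu,i}$. Given the design and the past, the term $t$ in (6) has mean zero. The corresponding sum $\tilde\Phi_i$ is therefore a supermartingale with $\tilde\Phi_0\le e$.

By Markov's inequality, with probability at least $1-\eta'$ we have $\|\tilde B_{\nu,n}\|\le12\Gamma_{\nu,n}+\log\{e/(\pi_\nu\eta')\}$ for every $\nu$. The sum in (5) equals $B_{\nu,n}-\tilde B_{\nu,n}$, which proves the lemma. ∎

### C.2 Proof of Theorem 3

Work on the event in Lemma 4 with $\eta'=\eta$. For a check at level $j$, the right-hand side of (5) is at most $24\Gamma_{\nu,n}+2\ell_j$.

For each $j$, choose $(S_j,a^j,b^j)\in\mathcal S_j$ that approximates the true pair $(f,g)$ to within $\gamma_j$. Let $d_i^j$ be the corresponding vector $d_i$ evaluated at $m_i$, and put $V_j=\sum_i\|d_i^j\|^2$.

*Accuracy on the split.* Let $\varepsilon_i=f_i-a_i^j$ for $i\in S_j$, and $\varepsilon_i=g_i-b_i^j$ otherwise. The check of Kind I gives
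$$V_j+\sum_i\langle d_i^j,\varepsilon_i\rangle\le V_j/4+192\ell_j.$$
Since $|\langle d,\varepsilon\rangle|\le\|d\|^2/4+\|\varepsilon\|^2$, we obtain
$$V_j\le2\sum_i\|\varepsilon_i\|^2+384\ell_j\le2n\gamma_j^2+384\ell_j.\tag{7}$$

*The coarsest level.* Define
$$L_i^j=\begin{cases}(a_i^j-p_i)\otimes(g_i-q_i),&i\in S_j,\\ (f_i-p_i)\otimes(b_i^j-q_i),&i\notin S_j.\end{cases}$$
The check of Kind II, together with (7), gives
$$\Big\|\sum_iL_i^J\Big\|\le V_J/4+192\ell_J\le n\gamma_J^2/2+288\ell_J.\tag{8}$$

*Successive levels.* Let $j>J$. First consider the indices that lie in both of $S_{j-1}$ and $S_j$, or in neither. For these, $L_i^j-L_i^{j-1}$ equals $(a_i^j-a_i^{j-1})\otimes(g_i-q_i)$ or $(f_i-p_i)\otimes(b_i^j-b_i^{j-1})$. The difference between the two approximations has norm at most $3\gamma_j$.

If $\ell_j\le n$, the check of Kind III has $\Gamma_{\nu,n}\le\ell_j/36$. It bounds the norm of the sum over these indices by
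$$\frac{8\ell_j}{3\lambda_j}=48\gamma_j\sqrt{n\ell_j}.$$
If $\ell_j>n$, the same bound is trivial, since each term has norm at most $6\gamma_j$.

Now consider the remaining indices. For $i\in S_{j-1}\setminus S_j$,
$$L_i^j-L_i^{j-1}=(f_i-a_i^{j-1})\otimes d_i^j+d_i^{j-1}\otimes(b_i^j-g_i).$$
For $i\in S_j\setminus S_{j-1}$,
$$L_i^j-L_i^{j-1}=d_i^j\otimes(g_i-b_i^{j-1})+(a_i^j-f_i)\otimes d_i^{j-1}.$$
In both cases the norm is at most $2\gamma_j\|d_i^j\|+\gamma_j\|d_i^{j-1}\|$. By the Cauchy–Schwarz inequality and (7), these indices contribute at most $6n\gamma_j^2+60\gamma_j\sqrt{n\ell_j}$. Hence
$$\Big\|\sum_i(L_i^j-L_i^{j-1})\Big\|\le6n\gamma_j^2+108\gamma_j\sqrt{n\ell_j}.\tag{9}$$

*The finest level.* We have $\|(f_i-p_i)\otimes(g_i-q_i)-L_i^{J'}\|\le2\gamma_{J'}$. Combine this with (8), (9) and $\sum_{j>J}6\gamma_j^2=2\gamma_J^2$. It follows that the norm of the bias (1) is at most the sum of the last four terms of (3).

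*The martingale term.* Reveal $z_1,\dots,z_n$ one at a time, and then reveal $w_1,\dots,w_n$. Given the design and the earlier responses, $(x_i-p_i)\otimes(y_i-q_i)$ has mean $\mathscr C_P(z_i)+(f_i-p_i)\otimes(g_i-q_i)$.

Thus $n(\bar{\mathscr R}-\mathscr K_P)$, less $n$ times the bias, is the final value of a martingale. It has $n$ increments of norm at most $2$, followed by $n$ increments of norm at most $8$.

By Pinelis (1994, Theorem 3.5), a Hilbertian martingale with increments bounded by $c_l$ has norm exceeding $t$ with probability at most $2\exp\{-t^2/(2\sum_lc_l^2)\}$. Here $\sum_lc_l^2=68n$. Taking $t=12\sqrt{n\log(2/\eta)}$ makes this probability at most $\eta$. ∎

### C.3 Proof of Theorem 1(b)

Suppose that $\mathcal M$ is not interpolating. By Lemma 3, $D_\gamma(z^{(n)})/n\to0$ in probability for every $\gamma$ and every distribution of $Z$. Use the covers of Proposition 1, and choose $J=J'\le n$ to minimise (3). Then $\Delta_n\to0$ in probability under every distribution.

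Let $E_1,E_2,\dots$ enumerate a countable algebra that generates the $\sigma$-algebra of $\mathcal Z$. Let $a^{(1)},a^{(2)},\dots$ enumerate the simple functions over this algebra with values in a countable dense subset of the unit ball of $\mathcal H_X$. For every $\mu$, these are $L^2(\mu)$-dense among the Borel functions into that ball.

For each $t\le n$, add a check of Kind I, with weight $2^{-t-2}$, for the split with $S=[n]$ and $a_i=a^{(t)}(z_i)$. The total weight is at most $1$, so Theorem 3 still holds.

Let $Q$ be any distribution, in the model or not, with regression functions $f,g$. Fix $t$. By Lemma 4 and the derivation of (7),
$$\frac1n\sum_i\|f_i-p_i\|^2\le\frac6n\sum_i\|f_i-a^{(t)}(z_i)\|^2+O_Q(1/n).$$
Since $t$ is arbitrary, the left-hand side tends to zero in probability. The bias (1) then tends to zero as well, so $\bar{\mathscr R}\to\mathscr K_Q$ in probability. The test is therefore consistent whenever $\mathscr K_Q\ne0$.

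Finally, for each $l\le n$, apply this test to $(X,\mathbb 1_{E_l}(Z)Y,Z)$ with $2\eta=\alpha2^{-l}$. Covers for the transformed model are obtained by multiplying each $b_i$ by $\mathbb 1_{E_l}(z_i)$. Reject if any of these tests rejects.

The size is at most $\alpha$. If $\mathscr C_Q(Z)$ is not almost surely zero, then $\mathbb E_Q\{\mathbb 1_{E_l}(Z)\mathscr C_Q(Z)\}\neq0$ for some $l$, and the $l$th test is consistent. ∎

### C.4 Proofs of Theorems 2(a) and 4(a)

Take $2\eta=\min(\alpha,1-\beta)$. Given an alternative $Q$, add its regression functions to the model. This requires one extra split at each level, and so increases $H_j$ by at most $\log2$. Theorem 3 gives $\rho_n(\mathcal M)\le2\sup_{z^{(n)}}\Delta_n$ for these enlarged covers. For alternatives in $\mathcal P(\mathcal M)$ no enlargement is needed, so one test serves for all of them.

For Theorem 2(a), fix $J=J'$. Proposition 1 gives $H_J=O(\log^2n)$ uniformly over designs. Hence $\limsup_n\rho_n\le2(3\gamma_J^2+2\gamma_J)$, and we let $J\to\infty$.

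For Theorem 4(a), put $r=\max\{r_n(D),1/n\}$. Since $\|\mathscr K_Q\|\le1$, we may assume that $r\le2^{-10}$. Choose $J\le J'$ with
$$\sqrt r\le\gamma_J<2\sqrt r,\qquad16r\le\gamma_{J'}<32r.$$
Let $J\le j\le J'$ and $\gamma=\gamma_j/8$. Since $\gamma>r$, the definition of $r_n$ gives $\min\{\gamma\sqrt{D_\gamma/n},\,D_\gamma/n\}\le r$. Using $\gamma_j^2\le4r$, we deduce that
$$\frac{D_\gamma}n\le\max\Big(r,\frac{r^2}{\gamma^2}\Big)\le\frac{64r^2}{\gamma_j^2}.$$

In finite dimensions, the nets in Proposition 1 can be chosen with $\log N=O(\log n)$ at all these scales. Also $j=O(\log n)$, and $1/n\le4r^2/\gamma_j^2$. We may therefore take
$$\frac{\ell_j}n\le\frac{Cr^2\log^2n}{\gamma_j^2}.$$
Each of the $O(\log n)$ summands in (3) is then $O(r\log n)$. The terms $\gamma_J^2$, $\ell_J/n$ and $\gamma_{J'}$ are $O(r\log^2n)$. Since $n^{-1}\log^2n=O(n^{-1/2})$, we conclude that $\Delta_n\le C\{n^{-1/2}+r_n(D)\log^2n\}$. ∎
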